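\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cp}{\mathcal C}
\DeclareMathOperator{\dist}{dist}

\title[The backscattering problem for obstacles]{Global uniqueness in the backscattering problem for sound-soft obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Backscattering data on any open set of frequencies and directions determine an arbitrary compact sound-soft obstacle with connected complement, up to a set of capacity zero. This holds in every dimension $n\ge2$, even if the sound speed around the obstacle is unknown. The proof is constructive, and in odd dimensions it gives logarithmic stability for $C^2$ obstacles.
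\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset B(0,\rho)$ be a compact set in $\R^n$, $n\ge2$, with connected complement $\Omega$. Let $c(x)$ be a measurable sound speed, bounded above and below by positive constants and equal to $1$ outside $B(0,\rho)$. Waves around the sound-soft obstacle $K$ obey
\begin{equation}\label{wave}
(c^{-2}\partial_t^2-\Delta)u=0\quad\text{in }\R\times\Omega,\qquad u=0\quad\text{on }\R\times K.
\end{equation}
We prove that the echoes returning in the direction of the source determine $K$. Nothing is assumed about the size, the shape or the regularity of the obstacle, and $c$ need not be known.

The central question in inverse backscattering is whether uniqueness holds for large scatterers of a general form. For stationary potentials, there are local and generic results \cite{ER,S92}, and uniqueness under a control of the angular derivatives \cite{RU}. For time-dependent potentials, Nursultanov, Oksanen and Stefanov \cite{NOS} proved uniqueness and Lipschitz stability under a smallness assumption. A sound-soft obstacle is the opposite extreme, a potential equal to $+\infty$ on $K$.

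For obstacles, it has been known since the work of Majda \cite{M76,M77} and of Lax and Phillips \cite{LP77} that backscattering determines the convex hull. Kress and Rundell \cite{KR} obtained a local result near a disk, and Christiansen \cite{Chr} recovered strictly convex analytic obstacles from two directions. Convex obstacles, together with their boundary conditions, were recently recovered from far field backscattering in \cite{LLS} and from near field backscattering in \cite{LL}. To our knowledge, uniqueness for general non-convex obstacles has been open, even for smooth boundaries and $c=1$; see the accounts in \cite{LL,Liu}.

The results on convex bodies rest on the first reflection at high frequency, which does not reach the hidden parts of a cavity. We work at zero frequency instead. The first term in the low frequency expansion of the resolvent that is not even in the frequency has rank one. By reciprocity, in the backscattering direction its two factors coincide, so its contribution is a \textit{square}. It is mixed with other unknown terms, but these disappear on the complex null cone, which can be reached by Fourier analysis on great circles. A square root then gives all multipole moments of the equilibrium measure of $K$, and those determine $K$.

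Several ingredients are classical. For low frequency expansions and their rank one terms, see \cite{JK,DK,CD}. Low frequency moments measured at all observation angles have been used for shape reconstruction, see \cite{Cha}, and low frequencies were used in \cite{LiuLiu} to separate an obstacle from the medium around it. Diagonal values of spectral projections are used for an interior backscattering problem in \cite{Liu}. Our last step is a form of Schiffer's argument, see \cite{CK}, and \cite{Ron} for rough scatterers. The new step is the recovery of the equilibrium potential from backscattering alone.

We do not settle the problem for general potentials, for sound-hard obstacles, or at a single frequency. Remark~\ref{rem_pot} describes what the method gives for potentials.

\section{Main Results}
We use the time-harmonic form of \eqref{wave}; the direct problem is treated in Appendix~\ref{app_A}. Let $H_0^1(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in $H^1(\R^n)$. We say that $u\in H^1_{\rm loc}(\R^n)$ \textit{vanishes on $K$} if $\chi u\in H_0^1(\Omega)$ for all $\chi\in C_0^\infty(\R^n)$. For $k>0$ and $\omega\in\Sph$, there is a unique $u\in H^1_{\rm loc}(\R^n)$ such that
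\begin{equation}\label{helm}
(\Delta+k^2c^{-2})u=0\ \text{ in }\Omega,\qquad u\text{ vanishes on }K,\qquad u-e^{ik\omega\cdot x}\text{ is outgoing}.
\end{equation}
The scattering amplitude $A$ is defined by
\[
u(r\omega')=e^{ikr\omega\cdot\omega'}-\frac{i}{2k}\Big(\frac{k}{2\pi i r}\Big)^{(n-1)/2}e^{ikr}\big(A(k,\omega',\omega)+o(1)\big),\qquad r\to\infty,
\]
and the \textit{backscattering amplitude} is $\beta(k,\omega)=A(k,-\omega,\omega)$. Subscripts $1$ and $2$ will refer to two pairs $(K_1,c_1)$ and $(K_2,c_2)$ as in the Introduction.

\begin{theorem}\label{thm_1}
Let $n\ge2$. If $\beta_1=\beta_2$ on a non-empty open subset of $(0,\infty)\times\Sph$, then $H_0^1(\Omega_1)=H_0^1(\Omega_2)$; that is, $K_1$ and $K_2$ differ by a set of capacity zero. In particular, $K_1=K_2$ if both are closures of open sets.
\end{theorem}

Sets of capacity zero do not affect \eqref{helm}, so no more can be said about $K$. The theorem covers trapping obstacles, infinitely many components, screens and fractals.

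The proof gives a reconstruction. For example, let $n=3$ and let $\mu$ be the equilibrium measure of $K$. Then $\beta$ is analytic at $k=0$, and for every orthonormal pair $\theta,\eta$,
\begin{equation}\label{recon}
\Big(\int e^{is(\theta+i\eta)\cdot x}\,d\mu(x)\Big)^2
=2i\sum_{l=0}^\infty\frac{(2s)^l}{(l+1)!}\int_0^{2\pi}\partial_k^{l+1}\beta(0,\theta\cos\varphi+\eta\sin\varphi)\,e^{il\varphi}\,d\varphi .
\end{equation}
Formula \eqref{multipole} below then gives the potential of $\mu$ near infinity. A smooth obstacle is found by continuing this harmonic function inward until it reaches the value $1$.

For the stability estimate, let $\mathcal K(r_0)$ be the class of non-empty $K$ as above that are closures of open sets with $C^2$ boundary and satisfy the interior and exterior ball conditions with radius $r_0$. We write $d_H$ for the Hausdorff distance.

\begin{theorem}\label{thm_2}
Let $n\ge3$ be odd and let $r_0,c_0,k_0>0$. There exist $C,\alpha>0$, depending only on $n,\rho,r_0,c_0,k_0$, with the following property. If $K_j\in\mathcal K(r_0)$, $c_j\ge c_0$, $0<\varepsilon\le1/2$, and $|\beta_1-\beta_2|\le\varepsilon$ on $(0,k_0)\times\Sph$, then
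\[
d_H(K_1,K_2)\le C|\log\varepsilon|^{-\alpha}.
\]
\end{theorem}

A logarithmic rate is to be expected, since inverse obstacle scattering is exponentially unstable even when all observation angles are available \cite{DR}.

\section{Proofs}
\subsection{A formula for the backscattering amplitude}\label{sec_formula}
Fix the fundamental solution of $-\Delta$ given by
\[
\Phi(x)=\frac{|x|^{2-n}}{(n-2)|\Sph|}\quad(n\ge3),\qquad \Phi(x)=\frac1{2\pi}\log\frac{2\rho}{|x|}\quad(n=2).
\]
Let $G_0$ be the convolution with $\Phi$. For $k>0$, let $G_k$ be the convolution with the outgoing fundamental solution $\Phi_k$ of $-\Delta-k^2$.

Let $X$ and $X_K$ be the spaces of elements of $H^{-1}(\R^n)$ supported in $\overline{B(0,\rho)}$ and in $K$, respectively, and let $Y=H^1(B(0,2\rho))$. The pairing $\langle f,v\rangle$ of $f\in X$ and $v\in Y$ is \textit{bilinear}. The operator $G_0:X\to Y$ is bounded, symmetric and coercive, see Lemma~\ref{lem_coer}. By the Lax--Milgram lemma, for each $v\in Y$ there is a unique $Tv\in X_K$ with
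\begin{equation}\label{T}
\langle g,G_0Tv\rangle=\langle g,v\rangle\qquad\text{for all }g\in X_K,
\end{equation}
and the norm of $T:Y\to X$ has a bound depending only on $n$ and $\rho$. We need three consequences of \eqref{T}.
\begin{itemize}
\item[(i)] $T$ is symmetric, because $\langle Tv,v'\rangle=\langle Tv,G_0Tv'\rangle$.
\item[(ii)] $TG_0$ is a projection of $X$ onto $X_K$. Thus $\Pi:=\Id-TG_0$ is a projection with kernel $X_K$.
\item[(iii)] A function $u\in H^1_{\rm loc}(\R^n)$ vanishes on $K$ if and only if $Tu=0$. Indeed, $X_K$ is the annihilator of $H_0^1(\Omega)$, and it is preserved by multiplication by smooth functions.
\end{itemize}
For $\xi\in\mathbb C^n$, put $e_\xi(x)=e^{i\xi\cdot x}$, and define
\begin{equation}\label{mu}
\mu=T1,\qquad M(\xi)=\langle\mu,e_\xi\rangle,\qquad \cp=M(0),\qquad w=1-\Phi*\mu .
\end{equation}
When $n\ge3$, $\mu$ is the equilibrium measure of $K$ and $\cp$ is its capacity. In all dimensions, $\mu$ is real and $\cp=\langle\mu,G_0\mu\rangle$. Hence
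\begin{equation}\label{cap}
\cp\ge0,\qquad\text{and }\cp=0\text{ only if }\mu=0 .
\end{equation}
The function $w$ is harmonic in $\Omega$, and it vanishes on $K$ by (ii) and (iii).

We write $m=1-c^{-2}$, and regard the multiplication by $m$ as an operator from $Y$ to $X$. The next proposition is proved in Appendix~\ref{app_A}.

\begin{proposition}\label{pr_1}
For every $k>0$, the operator $L_k=\Id+T(G_k-G_0)+k^2\Pi mG_k$ is invertible on $X$, problem \eqref{helm} has a unique solution, and
\begin{equation}\label{beta}
\beta(k,\omega)=\big\langle L_k^{-1}(T+k^2\Pi m)e_{k\omega},\,e_{k\omega}\big\rangle .
\end{equation}
The function $\beta$ is real analytic on $(0,\infty)\times\Sph$.
\end{proposition}

\subsection{Low frequency expansion}
Let $\kappa_n^{-1}=4(4\pi)^{n/2-1}\Gamma(n/2)$, let $\gamma$ be Euler's constant, and set
\begin{equation}\label{lambda}
\lambda(k)=\begin{cases}
i\kappa_nk^{n-2},& n\text{ odd},\\[2pt]
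-\frac2\pi\kappa_nk^{n-2}\log k,& n\ge4\text{ even},\\[2pt]
\frac i4-\frac1{2\pi}(\log(\rho k)+\gamma),& n=2.
\end{cases}
\end{equation}

\begin{proposition}\label{pr_2}
There are entire functions $R(z)$ and $E(z)$, with values in the compact operators from $X$ to $Y$, such that
\[
G_k=G_0+k^2R(k^2)+\lambda(k)E(k^2),\qquad E(0)f=\langle f,1\rangle .
\]
\end{proposition}

\begin{proof}
With $r=|x|$ and $p=n/2-1$, we have $\Phi_k=\frac i4\big(\frac{k}{2\pi r}\big)^p(J_p+iY_p)(kr)$. The function $t^{-p}J_p(t)$ is entire in $t^2$. So is $t^pY_p(t)$ for odd $n$, and so is $t^p\big(Y_p(t)-\frac2\pi J_p(t)\log t\big)$ for even $n$. Therefore
\[
\Phi_k=r^{2-n}\mathcal Y(k^2r^2)+\kappa_nk^{n-2}\mathcal J(k^2r^2)\times
\begin{cases} i,& n\text{ odd},\\ i-\frac2\pi\log(kr),& n\text{ even},\end{cases}
\]
where $\mathcal J$ and $\mathcal Y$ are entire and $\mathcal J(0)=1$. Moreover, $r^{2-n}\mathcal Y(0)=\Phi$ if $n\ge3$, and $\mathcal Y(0)=(\log2-\gamma)/(2\pi)$ if $n=2$. In each case,
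\begin{equation}\label{series}
\Phi_k=\Phi+\lambda(k)\mathcal J(k^2r^2)+\sum_{j\ge1}k^{2j}r^{2-n+2j}(a_j+a_j'\log r),
\end{equation}
where $\sum_j(|a_j|+|a_j'|)t^j<\infty$ for all $t>0$.

For $j\ge1$, the functions $r^{2-n+2j}$, $r^{2-n+2j}\log r$ and $r^{2j-2}$ have norms at most $C^j$ in $W^{3,1}(B(0,4\rho))$. The convolutions with them map $X$ to $H^2(B(0,2\rho))$ with bounds of the same form, and the latter space embeds compactly in $Y$. We let $E(z)$ be the convolution with $\mathcal J(zr^2)$, and define $zR(z)$ by the sum in \eqref{series} with $k^2=z$.
\end{proof}

\subsection{Sketch of the main idea}
Take $n=3$ and $c=1$. Then
\[
\frac{e^{ikr}}{4\pi r}=\frac{\cos kr}{4\pi r}+\frac{ik}{4\pi}\,\frac{\sin kr}{kr}.
\]
Put $\xi=k\omega$. Since $k^2=\xi\cdot\xi$, everything in \eqref{beta} is analytic in $\xi$ near $\xi=0$, except for the factor $ik/4\pi$ above. Separating its even and odd powers, we get
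\[
\beta=\beta_{\rm e}(\xi)+|\xi|\,\beta_{\rm o}(\xi),
\]
where $\beta_{\rm e}$ and $\beta_{\rm o}$ are analytic near the origin, and both are determined by $\beta$. In the Born approximation for a potential the second term is absent. It is an effect of multiple scattering, and it is the term that we use.

Now let $\xi$ be complex with $\xi\cdot\xi=0$. The frequency is then zero, so $\sin(kr)/(kr)$ becomes the rank one kernel $1$, while the incident wave $e_\xi$ is still a non-trivial harmonic function. We obtain
\[
\beta_{\rm o}(\xi)=-\frac i{4\pi}\langle Te_\xi,1\rangle\langle T1,e_\xi\rangle=-\frac i{4\pi}M(\xi)^2 .
\]
The sign of the square root is fixed by $M(0)>0$. The values of $M$ on the null cone encode the integrals of harmonic polynomials against $\mu$, and these give $w$ near infinity.

\subsection{Proof of the main result}
We first treat $k\omega$, $k^2$ and $\lambda(k)$ as independent variables $\xi$, $z$ and $\lambda$. Set
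\begin{align*}
G(z,\lambda)&=G_0+zR(z)+\lambda E(z),\\
L(z,\lambda)&=\Id+T\big(G(z,\lambda)-G_0\big)+z\Pi m\,G(z,\lambda),\\
F(\xi,z,\lambda)&=\big\langle L(z,\lambda)^{-1}(T+z\Pi m)e_\xi,\,e_\xi\big\rangle .
\end{align*}
The function $F$ is holomorphic wherever $L$ is invertible. By Propositions~\ref{pr_1} and~\ref{pr_2},
\begin{equation}\label{betaF}
\beta(k,\omega)=F(k\omega,k^2,\lambda(k)).
\end{equation}

\begin{lemma}\label{lem_square}
If $1+\lambda\cp\ne0$, then $L(0,\lambda)$ is invertible and
\[
F(\xi,0,\lambda)=\langle Te_\xi,e_\xi\rangle-\frac{\lambda}{1+\lambda\cp}\,M(\xi)^2 .
\]
\end{lemma}

\begin{proof}
We have $L(0,\lambda)f=f+\lambda\langle f,1\rangle\mu$, and therefore
\begin{equation}\label{inverse}
L(0,\lambda)^{-1}g=g-\frac{\lambda}{1+\lambda\cp}\langle g,1\rangle\mu .
\end{equation}
Apply this to $g=Te_\xi$ and pair the result with $e_\xi$. By the symmetry of $T$, we have $\langle Te_\xi,1\rangle=\langle T1,e_\xi\rangle=M(\xi)$.
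\end{proof}

Next, we extract $M^2$ on the null cone from real data. Let $\theta,\eta\in\R^n$ be orthonormal and put $\zeta=\theta+i\eta$. For $l=0,1,2,\dots$, define $b_l(k)$ and $d_l$ by
\begin{equation}\label{bl}
b_l(k)=\Big(\frac2k\Big)^l\frac1{2\pi}\int_0^{2\pi}\beta(k,\theta\cos\varphi+\eta\sin\varphi)\,e^{il\varphi}\,d\varphi,
\qquad M(s\zeta)^2=\sum_{l\ge0}d_ls^l .
\end{equation}

\begin{lemma}\label{lem_key}
The following expansions hold as $k\to0+$.

(a) If $n\ge3$, there is a polynomial $P_l$ of degree less than $(n-2)/2$ such that
\[
b_l(k)=P_l(k^2)-d_l\,\lambda(k)+o(|\lambda(k)|).
\]

(b) If $n=2$, there are constants $P_l$, with $P_0=\cp$, such that
\[
b_l(k)=P_l-\frac{d_l\,\lambda(k)}{1+\lambda(k)\cp}+O(k^2|\log k|).
\]

In both cases, $\beta$ determines the entire function $s\mapsto M(s\zeta)$.
\end{lemma}

\begin{proof}
Expand
\[
F(s\zeta+t\bar\zeta,z,\lambda)=\sum_{a,j\ge0}F_{a,j}(z,\lambda)s^at^j .
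\]
We have $k(\theta\cos\varphi+\eta\sin\varphi)=s\zeta+t\bar\zeta$ with $s=ke^{-i\varphi}/2$ and $t=ke^{i\varphi}/2$. Only the terms with $a=l+j$ survive the integration in \eqref{bl}. By \eqref{betaF},
\begin{equation}\label{Hl}
b_l(k)=H_l(k^2,\lambda(k)),\qquad H_l(z,\lambda):=\sum_{j\ge0}F_{l+j,j}(z,\lambda)\Big(\frac z4\Big)^j .
\end{equation}
The value $H_l(0,\lambda)=F_{l,0}(0,\lambda)$ is the coefficient of $s^l$ in $F(s\zeta,0,\lambda)$. Lemma~\ref{lem_square} thus gives
\begin{equation}\label{H0}
H_l(0,\lambda)=H_l(0,0)-\frac{d_l\,\lambda}{1+\lambda\cp},\qquad H_0(0,0)=\cp .
\end{equation}

Let $n\ge3$. Since $L(0,0)=\Id$, the inverse of $L$ is bounded near $(0,0)$. The Cauchy estimates on $|s|=|t|=1$ bound all $F_{a,j}$ there by one constant, so $H_l$ is holomorphic near $(0,0)$. As $\lambda(k)\to0$, \eqref{H0} implies
\[
b_l(k)=H_l(k^2,0)-d_l\,\lambda(k)+o(|\lambda(k)|).
\]
The terms $k^{2j}$ with $2j\ge n-2$ in the Taylor series of $H_l(k^2,0)$ add up to $O(k^{n-1})$ for odd $n$, and to $O(k^{n-2})$ for even $n$. Both are $o(|\lambda(k)|)$, which proves (a). Since $\lambda(k)=o(k^{2j})$ when $2j<n-2$, the expansion in (a) determines the coefficients of $P_l$ one by one, and then $d_l$.

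Let $n=2$. By \eqref{cap} and \eqref{inverse}, $L(0,\lambda(k))^{-1}$ stays bounded as $k\to0$. The operator $L$ is affine in $\lambda$, so
\[
L(k^2,\lambda(k))-L(0,\lambda(k))=O(k^2|\log k|).
\]
Hence $F(\xi,k^2,\lambda(k))$ is bounded and equals $F(\xi,0,\lambda(k))+O(k^2|\log k|)$, uniformly for $\xi$ in compact subsets of $\mathbb C^n$. By the Cauchy estimates and \eqref{Hl}, we get $b_l(k)=H_l(0,\lambda(k))+O(k^2|\log k|)$. Together with \eqref{H0}, this proves (b).

Since $d_0=\cp^2$, part (b) gives $b_0(k)=\cp/(1+\lambda(k)\cp)+O(k^2|\log k|)$. If $\cp=0$, then $\lambda b_0\to0$, and all $d_l$ vanish by \eqref{cap}. If $\cp>0$, then $\lambda b_0\to1$ and $1/b_0-\lambda\to1/\cp$. In that case $\cp$ is known, and $d_l/\cp^2$ is the coefficient of $1/\lambda(k)$ in the expansion of $b_l(k)$.

In all dimensions we have now found $M(s\zeta)^2$. If it vanishes at $s=0$, then $M=0$ by \eqref{cap}. Otherwise $M(s\zeta)$ is its unique entire square root that is positive at $s=0$.
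\end{proof}

For $n=3$ we have $\lambda(k)=ik/4\pi$, so (a) reads $d_l=4\pi i\,b_l'(0)$. This is \eqref{recon}.

The Taylor coefficients of $M(s\zeta)$ give the moments $\mu_l(\zeta)=\langle\mu,(\zeta\cdot x)^l\rangle$, because
\begin{equation}\label{moments}
M(s\zeta)=\sum_{l\ge0}\frac{(is)^l}{l!}\mu_l(\zeta).
\end{equation}

\begin{lemma}\label{lem_mult}
Let $r>2\rho$ and $\theta\in\Sph$, and let $d\eta$ be the uniform probability measure on $\Sph\cap\theta^\perp$. If $n\ge3$, then
\begin{equation}\label{multipole}
1-w(r\theta)=\Phi(r\theta)\sum_{l\ge0}\binom{l+n-3}{l}r^{-l}\int\mu_l(\theta+i\eta)\,d\eta .
\end{equation}
If $n=2$, then
\[
1-w(r\theta)=\cp\,\Phi(r\theta)+\frac1{2\pi}\sum_{l\ge1}\frac{r^{-l}}{l}\int\mu_l(\theta+i\eta)\,d\eta .
\]
\end{lemma}

\begin{proof}
For $n\ge3$ and $x\cdot\theta>0$, we have Laplace's formula
\[
|x|^{2-n}=\int\big((\theta+i\eta)\cdot x\big)^{2-n}\,d\eta .
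\]
Indeed, both sides are harmonic in this half-space and symmetric about the axis $\R\theta$, and they agree on the axis. Take $x=r\theta-y$, expand $(r-(\theta+i\eta)\cdot y)^{2-n}$ in powers of $1/r$, and apply $\mu$ in $y$. The series converges in $Y$ because $|(\theta+i\eta)\cdot y|\le|y|$. For $n=2$, use $|r\theta-y|=|r-(\theta+i\eta)\cdot y|$ and expand the logarithm.
\end{proof}

It remains to recover $K$ from $w$. We avoid boundary integrals, since no regularity is available.

\begin{lemma}\label{lem_sch}
If $w_1=w_2$ for large $|x|$, then $H_0^1(\Omega_1)=H_0^1(\Omega_2)$.
\end{lemma}

\begin{proof}
Since $w_j$ is harmonic in $\Omega_j$,
\begin{equation}\label{test}
\int\nabla w_j\cdot\nabla h\,dx=0\qquad\text{for all compactly supported }h\in H_0^1(\Omega_j).
\end{equation}
As $|x|\to\infty$, the function $w_j$ tends to $1$, or to $+\infty$ if $n=2$ and $\cp_j>0$. We may therefore take $h=\min(w_j,0)$ in \eqref{test}, and we get $w_j\ge0$. As $\Omega_j$ is connected, the strong maximum principle gives $w_j>0$ in $\Omega_j$.

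Let $V$ be the unbounded component of $\Omega_1\cap\Omega_2$. By analyticity, $w_1=w_2$ in $V$. Let $0\le\chi\in C_0^\infty(\R^n)$. Each $\chi w_j$ is an $H^1$ limit of non-negative Lipschitz functions with compact support in $\Omega_j$. The minimum of two such functions has compact support in $\Omega_1\cap\Omega_2$, and taking the minimum is continuous in $H^1$. Hence
\[
\chi\min(w_1,w_2)\in H_0^1(\Omega_1\cap\Omega_2).
\]
The multiplication by $\mathbf 1_V$ maps $H_0^1(\Omega_1\cap\Omega_2)$ to $H_0^1(V)$ and commutes with $\nabla$, as one sees on test functions. It follows that
\[
v:=\mathbf 1_V\min(w_1,w_2)=\mathbf 1_Vw_j
\]
belongs to $H^1_{\rm loc}(\R^n)$, vanishes on both $K_1$ and $K_2$, and satisfies $\nabla v=\mathbf 1_V\nabla w_j$.

Thus $h=w_j-v$ is admissible in \eqref{test}, and $\nabla h=(1-\mathbf 1_V)\nabla w_j$. We get $\int|\nabla h|^2dx=0$, so $h=0$. Consequently $w_1=v=w_2$ almost everywhere in $\R^n$.

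Finally, let $\phi\in C_0^\infty(\Omega_1)$. Then $\phi/w_1\in C_0^\infty(\Omega_1)$, and $\phi=(\phi/w_1)w_2$ belongs to $H_0^1(\Omega_2)$ because $w_2$ vanishes on $K_2$. This gives one inclusion, and the other follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_1}]
By analyticity, $\beta_1=\beta_2$ on all of $(0,\infty)\times\Sph$. Lemma~\ref{lem_key} gives $M_1(s\zeta)=M_2(s\zeta)$ for all $s$ and all $\zeta=\theta+i\eta$. By \eqref{moments} and Lemma~\ref{lem_mult}, $w_1=w_2$ for $|x|>2\rho$. Lemma~\ref{lem_sch} now yields $H_0^1(\Omega_1)=H_0^1(\Omega_2)$.

Taking annihilators, we get $X_{K_1}=X_{K_2}$. So no compact subset of $K_1\setminus K_2$ or of $K_2\setminus K_1$ supports a non-zero element of $H^{-1}(\R^n)$, which means that these sets have capacity zero. If $K_1$ and $K_2$ are closures of open sets, a non-empty difference would contain a ball, and hence $K_1=K_2$.
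\end{proof}

\begin{remark}\label{rem_near}
The argument also applies to point source data, for which convex obstacles were recovered in \cite{LL}. Let $n\ge3$ and $|x|=3\rho$. Send the wave $\Phi_k(\cdot-x)$ and record the scattered field at $x$. The result is minus the right-hand side of \eqref{beta}, with $\Phi_k(\cdot-x)$ in place of $e_{k\omega}$. By \eqref{series}, it is a holomorphic function of $(k^2,\lambda(k))$ near the origin. At $z=0$ the incident wave is $\Phi(\cdot-x)+\lambda$, so by \eqref{inverse} the coefficient of $\lambda$ is
\[
-2(1-w(x))+(1-w(x))^2=w(x)^2-1 .
\]
This determines $w>0$ on the sphere $|x|=3\rho$, hence outside it, and Lemma~\ref{lem_sch} applies.
\end{remark}

\begin{remark}\label{rem_pot}
Consider $-\Delta+q$ with a bounded $q\ge0$ supported in $B(0,\rho)$, of any size. By the Lippmann--Schwinger equation, \eqref{beta} holds with $m=0$ and the symmetric operator $T=(\Id+qG_0)^{-1}q$. Now $w$ is the zero energy solution, $\mu=qw$, and $\cp=\int qw^2dx+\langle\mu,G_0\mu\rangle$, so \eqref{cap} remains true. Lemmas~\ref{lem_square}--\ref{lem_mult} then show that backscattering determines $w$ outside $B(0,\rho)$. This amounts to one function of $n-1$ variables, which is enough for a boundary but not for a general $q$. For a sound-hard obstacle the zero energy solution is the constant $1$, and it carries no information.
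\end{remark}

\subsection{Proof of the stability estimate}
\begin{proof}[Proof of Theorem~\ref{thm_2}]
All constants below depend only on $n,\rho,r_0,c_0,k_0$. Since $d_H(K_1,K_2)\le2\rho$, we may assume that $\varepsilon$ is small.

The operators $T$, $\Pi$ and $m$ are uniformly bounded, and $\lambda(k)=i\kappa_nk^{n-2}$. By \eqref{betaF} and a Neumann series, $\beta_j(\cdot,\omega)$ extends to a uniformly bounded holomorphic function in a fixed disk $|k|<2k_1\le k_0$. The two constants theorem in this disk, slit along $[0,2k_1)$, gives
\[
|\beta_1(k,\omega)-\beta_2(k,\omega)|\le C\varepsilon^{a},\qquad |k|\le k_1,\ \omega\in\Sph,
\]
with some $a>0$. By Lemma~\ref{lem_key}(a), the coefficient of $k^{n-2}$ in $b_l(k)$ is $-i\kappa_nd_l$. By \eqref{bl} and the Cauchy estimates, the two values of $d_l$ differ by at most $C(2/k_1)^l\varepsilon^a$. Hence
\[
|M_1(s\zeta)^2-M_2(s\zeta)^2|\le C\varepsilon^a,\qquad|s|\le k_1/4 .
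\]

The number $M_j(0)$ is at least the capacity of a ball of radius $r_0$, and $M_j(s\zeta)$ is uniformly bounded for $|s|\le1$. Thus $|M_1(s\zeta)+M_2(s\zeta)|\ge1/C$ in a fixed smaller disk, and there $|M_1(s\zeta)-M_2(s\zeta)|\le C\varepsilon^a$. By \eqref{moments}, the two values of $\mu_l(\zeta)$ differ by at most $C^{l+1}l!\,\varepsilon^a$. Each of them is also bounded by
\[
C\|(\zeta\cdot x)^l\|_Y\le C(l+1)(2\rho)^l .
\]
In \eqref{multipole}, use the first bound for $l\le N$ and the second for $l>N$. This gives
\[
|w_1(x)-w_2(x)|\le C^{N+1}N!\,\varepsilon^a+C2^{-N},\qquad|x|\ge8\rho .
\]
With $N=\lfloor|\log\varepsilon|^{1/2}\rfloor$, the right-hand side is at most $C2^{-|\log\varepsilon|^{1/2}}$. The claim now follows from Theorem~\ref{thm_B}.
\end{proof}

\appendix
\section{Scattering theory for compact obstacles}\label{app_A}
We collect here the facts about the direct problem used in Section~\ref{sec_formula}. For $c=1$, integral equations in $X_K$ for general compact sets $K$ are studied in \cite{CW}.

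\begin{lemma}\label{lem_coer}
The operator $G_0:X\to Y$ is bounded and symmetric. Moreover, $\langle\bar f,G_0f\rangle\ge\|f\|_{H^{-1}}^2/C$ for all $f\in X$, where $C$ depends only on $n$ and $\rho$.
\end{lemma}

\begin{proof}
Boundedness follows from local elliptic regularity, and symmetry holds because $\Phi$ is even. For $n\ge3$,
\begin{equation}\label{energy}
\langle\bar f,\Phi*f\rangle=(2\pi)^{-n}\int|\xi|^{-2}|\hat f(\xi)|^2\,d\xi\ge\|f\|^2_{H^{-1}} .
\end{equation}
For $n=2$, \eqref{energy} holds for compactly supported $f\in H^{-1}$ with $\langle f,1\rangle=0$. Let $\sigma$ be the uniform probability measure on the circle $|x|=2\rho$. By our normalization of $\Phi$, we have $\Phi*\sigma=0$ for $|x|\le2\rho$. So for $f\in X$, the left-hand side of \eqref{energy} does not change when $f$ is replaced by $f'=f-\langle f,1\rangle\sigma$. It is therefore at least $\|f'\|^2_{H^{-1}}$. Finally, $f=\chi f'$ for a fixed cutoff function $\chi$.
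\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_1}]
If $u$ solves \eqref{helm}, then $f=(\Delta+k^2)u$ belongs to $X$. Since an outgoing solution of the Helmholtz equation in all of $\R^n$ is zero,
\begin{equation}\label{rep}
u=e_{k\omega}-G_kf .
\end{equation}
A function of the form \eqref{rep} with $f\in X$ solves \eqref{helm} if and only if $f-k^2mu\in X_K$ and $Tu=0$. The projection $\Pi$ has kernel $X_K$, and $Tu\in X_K$. These two conditions are therefore equivalent to the single equation $\Pi(f-k^2mu)=Tu$. Substituting \eqref{rep} and using $\Pi+TG_0=\Id$, we can write it as
\begin{equation}\label{LS}
L_kf=(T+k^2\Pi m)e_{k\omega}.
\end{equation}

The operator $L_k-\Id$ is compact, by Proposition~\ref{pr_2} and the compactness of $m:Y\to X$. Suppose that $L_kf=0$, and put $u=-G_kf$. As above, $u$ vanishes on $K$ and $f-k^2mu\in X_K$. Hence $\langle f,\bar u\rangle=k^2\int m|u|^2dx$ is real. Green's formula gives
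\[
\operatorname{Im}\int_{|x|=2\rho}\bar u\,\partial_ru\,dS=0 .
\]
By Rellich's theorem \cite{CK}, the outgoing function $u$ is zero for $|x|>2\rho$. By unique continuation, it is zero in the connected set $\Omega$. As an element of $H_0^1(\Omega)$, it is also zero almost everywhere on $K$. Thus $f=0$, and $L_k$ is invertible by the Fredholm alternative.

The asymptotics of $\Phi_k$ at infinity and \eqref{rep} give $A(k,\omega',\omega)=\langle f,e_{-k\omega'}\rangle$. Together with \eqref{LS}, this proves \eqref{beta}. By Proposition~\ref{pr_2}, $L_k$ is holomorphic in $k$ near $(0,\infty)$, so $\beta$ is real analytic.
\end{proof}

\section{Stable recovery from the equilibrium potential}
The estimate below is of a known type. We include a proof, which follows the two-step scheme of \cite{ABRV}. In this appendix, constants depend only on $n,\rho,r_0$.

\begin{theorem}\label{thm_B}
Let $n\ge3$ and $K_1,K_2\in\mathcal K(r_0)$. If $|w_1-w_2|\le\delta\le1/2$ for $|x|\ge8\rho$, then $d_H(K_1,K_2)\le C|\log\delta|^{-\alpha}$ with some $C,\alpha>0$.
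\end{theorem}

We will use two geometric facts. First, let $K\in\mathcal K(r_0)$ have exterior unit normal $\nu$. For $y\in\partial K$ and $0<t<r_0$, the exterior ball condition shows that $y$ is the unique point of $K$ nearest to $y+t\nu(y)$. Pushing along the normals retracts $\Omega$ onto $\{\dist(\cdot,K)\ge t\}$, so this set is path connected.

Second, the ends of a path in $\overline{B(0,9\rho)}$ can be joined by a chain of at most $C(\rho/s)^n$ points of the path, with steps of length at most $s<\rho$. Indeed, in a shortest such chain, points that are not consecutive are more than $s$ apart.

\begin{lemma}\label{lem_bar}
Let $n\ge3$ and $K\in\mathcal K(r_0)$. Then $w$ is subharmonic in $\R^n$, $0\le w\le1$, $|\nabla w|\le C$, and $w\ge\dist(\cdot,K)/C$ in $B(0,\rho)$.
\end{lemma}

\begin{proof}
The function $w$ is continuous, zero on $K$, harmonic in $\Omega$, and tends to $1$ at infinity. This gives the first two claims. For each ball $B(a,r_0)\subset K$, the maximum principle gives $w\le1-(r_0/|x-a|)^{n-2}$ in $\Omega$. Hence $w\le C\dist(\cdot,K)$, and the interior gradient estimate gives $|\nabla w|\le C$.

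Similarly, $w\ge1-(\rho/|x|)^{n-2}\ge1/2$ for $|x|\ge2\rho$. Harnack's inequality along a chain gives $w\ge1/C$ on $\{\dist(\cdot,K)\ge r_0/2\}$. For $y\in\partial K$ and $a=y+r_0\nu(y)$, the maximum principle in the annulus $r_0/2<|x-a|<r_0$ then gives $Cw\ge|x-a|^{2-n}-r_0^{2-n}$. Taking $x=y+t\nu(y)$ with $0<t<r_0/2$ proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
Put $h=w_1-w_2$ and $d=d_H(K_1,K_2)$. We may assume that $d>0$ and that $\delta$ is small. We use the three balls inequality \cite{KM}: there is $\vartheta\in(0,1)$, depending only on $n$, such that if $h$ is harmonic and $|h|\le1$ in $B(x,4s)$, then
\begin{equation}\label{three}
\sup_{B(x,2s)}|h|\le C\Big(\sup_{B(x,s)}|h|\Big)^{\vartheta}.
\end{equation}

For $0<r<\rho$, let $V_r$ be the unbounded component of $\{\dist(\cdot,K_1\cup K_2)>r\}$. Iterate \eqref{three} with $s=r/4$ along a chain in $V_r$ that starts on $|x|=9\rho$. This gives
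\begin{equation}\label{Vr}
|h|\le C\delta^{\vartheta^{N(r)}}\quad\text{on }\overline{V_r},\qquad N(r)=C(\rho/r)^n .
\end{equation}
At each point of $\partial V_r$, one of $w_1,w_2$ is at most $Cr$, so both are at most $C(r+\delta^{\vartheta^{N(r)}})$. By subharmonicity, the same bound holds on the compact set $\R^n\setminus V_r$, which contains $K_1\cup K_2$. The lower bound in Lemma~\ref{lem_bar} gives $d\le C(r+\delta^{\vartheta^{N(r)}})$. Fixing a small $r$, we conclude that $d\le r_0/4$ for all small $\delta$.

Interchanging the indices if necessary, choose $x_0\in K_2$ with $\dist(x_0,K_1)=d$. Write $x_0=y+d\nu$, where $y\in\partial K_1$ and $\nu$ is the exterior normal there, and put $x(t)=x_0+t\nu$. For $0<t\le t_0:=r_0/4$, we have $\dist(x(t),K_1)=d+t$, and hence $\dist(x(t),K_2)\ge t$.

The point $x(t_0)$ lies in the connected unbounded set $\{\dist(\cdot,K_1)\ge d+t_0\}$, whose distance from $K_1\cup K_2$ is at least $t_0$. Therefore $B(x(t_0),t_0/4)\subset V_{r_0/8}$. Let $t_j=(4/5)^jt_0$. Then $h$ is harmonic in $B(x(t_j),t_j)$, and
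\[
B(x(t_{j+1}),t_{j+1}/4)\subset B(x(t_j),t_j/2).
\]
By \eqref{three} and \eqref{Vr}, $|h(x(t_j))|\le C\delta^{\vartheta^{N+j}}$ with $N=N(r_0/8)$. Since $w_2(x_0)=0$, Lemma~\ref{lem_bar} gives
\[
d\le Cw_1(x_0)=Ch(x_0)\le C(4/5)^j+C\delta^{\vartheta^{N+j}} .
\]
Take the largest $j$ with $\vartheta^j\ge|\log\delta|^{-1/2}$. The first term is then at most $C|\log\delta|^{-\alpha}$, where $\alpha=\log(5/4)/(2|\log\vartheta|)$. The second is at most $C\exp(-\vartheta^N|\log\delta|^{1/2})$, which satisfies the same bound.
\end{proof}

\end{document}
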